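\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\newcommand{\F}{\mathbb{F}}
\newcommand{\eps}{\varepsilon}
\newcommand{\tO}{\widetilde{O}}
\newcommand{\bits}{\{0,1\}}
\DeclareMathOperator{\subw}{subw}

\title{Every Superlinear AGM Bound Can Be Beaten}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
On a database with $m$ tuples, a join query with fractional edge cover number $\rho^*$ has at most $m^{\rho^*}$ answers [Atserias, Grohe, Marx '08], and they can be listed in time $\tO(m^{\rho^*})$ [Ngo, Porat, R\'e, Rudra '12]. For some queries this much time was long believed necessary even to decide whether an answer exists. Recent algorithms for hypercliques removed the standard examples, which raises the question whether any example is left.

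We prove that none is. For \emph{every} join query with $\rho^*>1$, of any arity, the answers can be counted deterministically in time $O(m^{\rho^*-\eps})$ for some $\eps>0$. Moreover, for every $\xi>0$ they can be enumerated with delay $O(m^\xi)$ after preprocessing in time polynomially below $m^{\rho^*}$. For graph patterns, we count in subquadratic time every pattern that has neither $K_4$ nor the goggles graph as an induced minor. This includes all parallel path graphs, and it removes one of the three forbidden minors from the counting theorem of Bringmann and Gorbachev.

The recent algebraic algorithms need the candidate answers to form a grid on which every constraint ignores some coordinate. A general query has no such grid. We change coordinates between constraints and decompose each change into harmless terms and a term of low rank. To evaluate the low-rank terms, we keep several representations of the same intermediate result and repair each with the help of the others.
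\end{abstract}

\section{Introduction}

A join query asks for all assignments to a set of attributes that satisfy given relations. With binary relations this is the colored subgraph isomorphism problem. We regard the query as fixed and measure time in the number $m$ of input tuples.

The basic invariant of a query $H$ is its fractional edge cover number $\rho^*(H)$. The AGM bound says that the maximum number of answers is $\Theta(m^{\rho^*(H)})$~\cite{AGM}, and worst-case optimal join algorithms list them in time $\tO(m^{\rho^*(H)})$~\cite{NPRR,Vel}. These algorithms are optimal because the output can be that large. This argument does not apply to deciding, to counting, or to listing when there are fewer answers.

Bringmann and Gorbachev~\cite{BG} describe the resulting challenge, which is to find the best output-sensitive exponent of every query. They determined it for all subquadratic graph patterns, under hypotheses that Alman and Vassilevska Williams have since refuted~\cite{AVW}. It is therefore open again which of the classical exponents are real barriers. We settle this for the AGM exponent.

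\subsection{Counting and Detection}

Two methods are known to beat $m^{\rho^*}$. The first decomposes the query. For detection it achieves the submodular width $\subw(H)\le\rho^*(H)$ as the exponent~\cite{Marx,PANDA}. It gains nothing when $\subw(H)=\rho^*(H)$, which holds, for example, whenever every two attributes occur together in some relation.

The second method is algebraic. Fast matrix multiplication speeds up triangles~\cite{AYZ} and can be built into general query plans~\cite{AHS}, but it was not known to help for Loomis--Whitney queries. For those, the Hyperclique Hypothesis~\cite{LVW} implied that the exponent $\rho^*$ is optimal. That hypothesis was refuted in November 2026~\cite{Fis,ALPPW,CIMY}, and Alman, Li, Pant, Pratt, and Williams~\cite{ALPPW} deduced faster algorithms for all Loomis--Whitney queries. This leaves the general case.

\begin{center}
\emph{AGM Question: Is there a join query with $\rho^*>1$ for which\\ detection or counting requires time $m^{\rho^*-o(1)}$?}
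\end{center}

We show that the answer is no. Section~\ref{sec:example} gives a simple query on which the known algorithms get stuck.

\subsection{Listing and Enumeration}

Listing $t$ answers takes time at least $t$, so a speedup is possible only when $t$ is below the AGM bound. Very recently, triangles were shown to be listable in time $\tO(m^{3/2-\eps}+t)$~\cite{Rect}. We show that every query with $\rho^*>1$ can be listed polynomially faster than $m^{\rho^*}$ on all databases whose output is polynomially smaller than $m^{\rho^*}$.

\subsection{Formal Statement of Results}

\begin{definition}[Problem Definitions]
A \emph{join query} is a hypergraph $H=(V,E)$ without isolated vertices. A \emph{database} consists of a finite relation $R_e$ with attribute set $e$ for each $e\in E$, and $m$ is its total number of tuples. An \emph{answer} is a tuple over $V$ whose projection to each $e$ lies in $R_e$. The number of answers is denoted by $t$. The number $\rho^*(H)$ is the minimum of $\sum_e\lambda_e$ over all $\lambda\in\mathbb{R}_{\ge0}^E$ with $\sum_{e\ni v}\lambda_e\ge1$ for every $v\in V$.
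\end{definition}

\begin{theorem}[Main Result]\label{thm:main}
Let $H$ be a join query with $\rho^*=\rho^*(H)>1$.
\begin{itemize}
\item There is an $\eps>0$ such that the answers can be counted in time $O(m^{\rho^*-\eps})$.
\item For every $\xi>0$ there is an $\eps>0$ such that the answers can be enumerated with preprocessing time $O(m^{\rho^*-\eps})$ and delay $O(m^\xi)$. In particular, they can be listed in time $O(m^{\rho^*-\eps}+t\,m^\xi)$.
\end{itemize}
The algorithms are deterministic.
\end{theorem}

The condition $\rho^*>1$ is necessary, since the input has to be read.

For graph patterns we go further. A \emph{pattern} is a connected graph $H$ with at least two nodes. Its database is an $m$-edge host graph whose nodes are colored by the nodes of $H$. The \emph{$P$-graph} $P(\ell_1,\dots,\ell_r)$ has two poles joined by internally disjoint paths of lengths $\ell_1,\dots,\ell_r$. The \emph{goggles graph} consists of two $4$-cycles with one common node, plus an edge between the two nodes opposite to it. The subquadratic algorithms of~\cite{BG} cover exactly the patterns with no induced minor $K_4$, goggles, or $P(3,3,3)$.

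\begin{theorem}\label{thm:graphs}
If a pattern $H$ has neither $K_4$ nor the goggles graph as an induced minor, then its answers can be counted in time $O(m^{2-\eps})$ for some $\eps>0$. If $H$ is a $P$-graph, then for every $\xi>0$ there is also an $\eps>0$ such that its answers can be enumerated with preprocessing time $O(m^{2-\eps})$ and delay $O(m^\xi)$.
\end{theorem}

Each newly covered pattern has submodular width at least $2$~\cite{JR,BG}, so on all of them we beat the submodular width.

\subsection{Discussion}

Theorem~\ref{thm:main} is unconditional and assumes nothing about the database. Hence any hypothesis that implies a tight $m^{\rho^*-o(1)}$ lower bound for detecting or counting even one query with $\rho^*>1$ is false. The Hyperclique Hypothesis is one such hypothesis. The theorem also shows that submodular width is not the optimal exponent of any query with $\subw=\rho^*>1$.

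The result is qualitative. The saving $\eps$ comes from a recursion with rapidly shrinking parameters and is far too small to matter in practice.

\subsection{Open Problems}

The strongest statement one could hope for is that every cyclic query can be solved faster than $m^{\subw}$. We do not prove this. We also leave open whether the delay $m^\xi$ can be made constant, and whether Theorem~\ref{thm:main} extends to finding an answer of minimum weight.

\section{Proof Overview}

We state the main lemmas and derive Theorem~\ref{thm:main} from them. Their full proofs follow in later sections.

\subsection{Product Instances}

A function is \emph{accessible} if it can be evaluated in polylogarithmic time from tables that have already been computed. It \emph{ignores} a part of its argument if it does not depend on that part.

\begin{definition}[Product Instance]
A \emph{product instance} with parameter $\gamma\in(0,1]$ consists of finite sets $X_1,\dots,X_k$, the \emph{parts}, and accessible functions $f_1,\dots,f_r$ on $\Omega=X_1\times\dots\times X_k$, the \emph{factors}. Its \emph{volume} is $N=|\Omega|$. A part is \emph{large} if it has at least $N^\gamma$ elements. A factor \emph{compresses} $X_i$ if it depends on $x_i$ only through a given map $g$ on $X_i$ with at most $|X_i|N^{-\gamma}$ values. We require that at least two parts are large, and that every factor compresses two different parts or ignores a large part.
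\end{definition}

The maps $g$ are arbitrary, and different factors may use unrelated maps. If the factors are $0/1$-valued, a \emph{solution} is a point of $\Omega$ at which all of them are $1$.

\begin{lemma}[Reduction]\label{lem:reduction}
Let $H=(V,E)$ have $\rho=\rho^*(H)>1$, and let $\psi\colon(0,1]\to(0,1]$ be any function. There are $\sigma>0$, a finite set $\Gamma\subset(0,1]$, and an $\tO(m^{\rho-\sigma})$-time algorithm that partitions the answers into an explicit list and the solution sets of product instances. The instances form $O(1)$ families, and each family has a parameter $\gamma\in\Gamma$. It contains at most $m^{\psi(\gamma)}$ instances, each with at most $|V|$ parts, at most $2|E|$ factors with values in $\bits$, and volume $m\le N\le m^{\rho+\psi(\gamma)}$.
\end{lemma}

This is a stability statement for the AGM bound. Either a classical join plan saves a polynomial factor, or the inequalities behind the bound are nearly tight, and tightness forces a product.

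\begin{lemma}[Product Instances]\label{lem:product}
For all $k,r,\gamma$ and $\xi>0$ there is an $\eps>0$ with the following property. Consider a product instance with at most $k$ parts, at most $r$ factors, and parameter $\gamma$. Let its values lie in $\F_p$, where $p$ is a prime with $2\log N<p\le(\log N)^{O(1)}$. Then $\Omega$ can be partitioned into \emph{cells} of size $O(N^\xi)$ such that the sums of $f_1\cdots f_r$ over all cells can be computed in total time $O(N^{1-\eps})$.

A cell consists of consecutive elements of one part and a single element of every other part. The cells do not depend on $p$. The algorithm uses the values of the factors only in additions, subtractions, and multiplications.
\end{lemma}

\subsection{Algebraic Tools}

We treat functions on bit strings as vectors over $\F=\F_p$. A permutation $\tau$ of the strings acts by $v\mapsto v\circ\tau$. A \emph{weighted shift} is an operator of the form $(\Lambda v)(x)=d(x)\,v(x\oplus e)$ for a function $d$ and a fixed string $e$.

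The first tool replaces an exchange of two blocks of bits by a few weighted shifts, up to an error of low rank. Its proof is the interpolation argument that Alman and Williams~\cite{AW} used for the Walsh--Hadamard matrix. Closely related decompositions of swaps underlie the hyperclique algorithms~\cite{Fis,ALPPW}.

\begin{lemma}[Swap]\label{lem:swap}
Let $0<\theta\le1/10$ and $\theta^{-2}\le D\le\theta n$, with $D<p$. Let $A,B,C$ be disjoint sets of bit positions with $|A|=|B|\le n$ and $|C|=D$. Let $\tau$ be the involution of $\bits^{A\cup B\cup C}$ that exchanges the bits in $A$ with those in $B$ and flips the bits in $C$. Then
\[ \tau=\Lambda_1+\dots+\Lambda_L+R, \qquad L\le 2^{4\theta n}, \]
where the $\Lambda_h$ are weighted shifts and $R$ is as follows. The strings are partitioned into \emph{orbits} of size $2^D$, and the $C$-bits identify each orbit with $\bits^D$. Each of $\tau$ and $R$ acts on all orbits separately by one $2^D\times2^D$ matrix. For $R$ this matrix has rank at most $2^{(1-\theta^2)D}$.

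After time $\tO(8^D)$, a rank factorization of this matrix is known, and the shifts and orbits are accessible.
\end{lemma}

The second tool computes a sum of polynomially many products in essentially the time needed to write down one of them.

\begin{lemma}[Absorption]\label{lem:absorb}
For every integer $c\ge1$ and every $\delta\in(0,1)$ there are an integer $\kappa=\kappa(c,\delta)\ge1$ and a number $\eta=\eta(c,\delta)\in(0,1)$ with the following property. Let $Q$ be a power of two with $\log Q<p$. Let $Y=\bits^I$ with $|I|=O(\log Q)$, and let $I_1,\dots,I_c\subseteq I$ be disjoint sets of size at least $\kappa\log Q$. Let $U\in\F^{Q\times P}$ with $P\le Q^{1-\delta}$, and let $J\le Q^\eta$. For $\ell\in[J]$ and $i\in[c]$ let $w_\ell\colon[P]\times Y\to\F$ and $F_{i,\ell}\colon[Q]\times Y\to\F$ be accessible, where $F_{i,\ell}$ ignores $I_i$. Then all values of
\[ \sum_{\ell\in[J]}(Uw_\ell)\prod_{i\in[c]}F_{i,\ell} \]
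on $[Q]\times Y$ can be computed in time $Q^{1+o(1)}|Y|$. Here $U$ acts on the first argument, and products are pointwise.
\end{lemma}

\subsection{Proof of the Main Result}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Write $\rho=\rho^*$ and fix $\xi>0$. Let $\eps(\gamma)\le1$ be the constant of Lemma~\ref{lem:product} for $|V|$ parts, $2|E|$ factors, parameter $\gamma$, and cell exponent $\xi/(4\rho)$. Apply Lemma~\ref{lem:reduction} with $\psi(\gamma)=\eps(\gamma)/4$.

Run Lemma~\ref{lem:product} on every instance modulo $O(\log m)$ primes of size $\Theta(\log^2m)$. Chinese remaindering gives the exact number of solutions in every cell. A family with parameter $\gamma$ costs
\[ \tO\big(m^{\psi(\gamma)+(\rho+\psi(\gamma))(1-\eps(\gamma))}\big)\le\tO\big(m^{\rho-\eps(\gamma)/2}\big). \]
Since $\Gamma$ is finite, the total time is $O(m^{\rho-\eps})$ for some $\eps>0$.

To count, add up the cell counts and the length of the explicit list. To enumerate, store the nonempty cells, output the list, and then scan these cells one by one. Each has $O(m^{\xi/2})$ points and contains an answer, so the delay is $O(m^\xi)$.
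\end{proof}

\paragraph{Organization.}
Section~\ref{sec:example} explains the idea on an example, and Section~\ref{sec:prelim} contains preliminaries. We prove Lemma~\ref{lem:reduction} in Section~\ref{sec:reduction}, Lemma~\ref{lem:product} in Section~\ref{sec:product}, and Theorem~\ref{thm:graphs} in Section~\ref{sec:graphs}. Section~\ref{sec:algebra} proves Lemmas~\ref{lem:swap} and~\ref{lem:absorb}.

\section{Example: Comparing Two Tables}\label{sec:example}

Consider the query
\[ X(a_1,\dots,a_r)\ \wedge\ Y(b_1,\dots,b_r)\ \wedge\ T_1(a_1,b_1)\wedge\dots\wedge T_r(a_r,b_r). \]
For $r\ge2$ it has $\rho^*=2$. Suppose that each attribute takes $\sqrt m$ values, that $X$ and $Y$ have $m$ tuples each, and that any two attributes of $X$ or of $Y$ determine its tuple. We have to compute $\sum_{a\in X,\,b\in Y}\prod_iT_i(a_i,b_i)$, which is a product instance with two parts.

For $r=4$, use $(a_1,a_2,b_3,b_4)$ as coordinates on $X\times Y$. Each $T_i$ ignores one of them, so a hyperclique algorithm applies. For $r=5$ this fails, because $T_5$ depends on all four coordinates through two arbitrary Latin squares. Each $T_i$ has a coordinate system in which it ignores half of $X$ and half of $Y$, but the systems are related by arbitrary permutations.

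We multiply by the $T_i$ one after another and change coordinates in between. A change of coordinates consists of harmless steps and a constant number of swaps, each inside $X$ or inside $Y$. By Lemma~\ref{lem:swap}, a swap branches into weighted shifts, which are harmless, and a term of low rank.

The difficulty lies in this last term. View the current vector as an $X\times Y$ matrix. A low-rank term on $X$ asks for $m^{1-\Omega(1)}$ sparse linear combinations of its rows. Their total size is subquadratic, but together they read the whole matrix. Lemma~\ref{lem:absorb} computes each combination in time $m^{1+o(1)}$ if all rows are stored in compressed form. The result has compressed \emph{columns}, which is what a later swap on $Y$ needs. For a later swap on $X$ we also keep the old description of the rows, now with more summands. So we always hold two descriptions of one matrix, and every low-rank term uses one of them to rebuild the other.

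\section{Preliminaries}\label{sec:prelim}

We work on a word RAM with words of $O(\log m)$ bits. We write $[n]=\{1,\dots,n\}$, take logarithms to base $2$, and let $\tO$ hide polylogarithmic factors. A time bound with $o(1)$ in the exponent means that for each fixed $\zeta>0$ some algorithm achieves it with $\zeta$ in place of $o(1)$. Inputs are assumed to be larger than a suitable constant.

For a relation $R$ and a set $A$ of its attributes, $R[A]$ is the projection to $A$. For $A\subseteq B$, let $\deg_R(B\mid A)$ be the largest number of tuples of $R[B]$ that agree on $A$. A nonempty relation is \emph{$\sigma$-uniform} if
\[ \deg_R(B\mid A)\le m^\sigma\,|R[B]|/|R[A]|\qquad\text{for all }A\subseteq B. \]
The following splitting argument is standard; compare~\cite{Marx,JR}.

\begin{lemma}\label{lem:uniform}
For fixed $\sigma>0$ and fixed arity, a relation with at most $m$ tuples can be partitioned into $O(1)$ relations that are $\sigma$-uniform, in time $\tO(m)$.
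\end{lemma}

\begin{proof}
Suppose that the condition fails for $A\subseteq B$, and put $d=\deg_R(B\mid A)$. Split $R$ according to whether the $A$-value of a tuple has more than $dm^{-\sigma/2}$ extensions in $R[B]$. In the light piece, $\deg(B\mid A)$ drops by a factor $m^{\sigma/2}$. The heavy piece has at most $|R[B]|m^{\sigma/2}/d<|R[A]|m^{-\sigma/2}$ values on $A$. All degrees and projection sizes lie in $[1,m]$ and never increase, so the recursion has constant depth.
\end{proof}

\begin{lemma}[Bene\v{s}~\cite{Ben}]\label{lem:benes}
Let $X=B_1\times\dots\times B_b$, where $b$ is constant and each $|B_i|$ is a power of two. Every permutation $\pi$ of $X$ is a composition of $2b-1$ permutations that each change only one coordinate. These can be tabulated in time $\tO(|X|)$.
\end{lemma}

\begin{proof}
For each $x$, join the last $b-1$ coordinates of $x$ to those of $\pi(x)$. This gives a $|B_1|$-regular bipartite multigraph. Repeated halving along Euler tours splits it into perfect matchings indexed by $B_1$. First replace $x_1$ by the index of the matching that contains the edge of $x$. Then apply that matching to the other coordinates, recursively. Finally set the first coordinate to $\pi(x)_1$.
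\end{proof}

\section{Algorithms: from General Queries to Product Instances}\label{sec:reduction}

We prove Lemma~\ref{lem:reduction}. Fix an optimal cover $\lambda$ and let $E^+=\{e:\lambda_e>0\}$. Group the attributes into classes $V_1,\dots,V_k$ according to the edges of $E^+$ that contain them. Let $E_j$ be the set of edges of $E^+$ that contain $V_j$, so $\lambda(E_j)\ge1$. Number the classes so that $|E_1|\le\dots\le|E_k|$.

The constant $0<\sigma<\rho-1$ is chosen at the end. Constants in $O(\sigma)$ depend only on $H$. Whenever we can generate a superset of the current answers in time $\tO(m^{\rho-\sigma})$, we test its elements and add the answers to the explicit list. We call this \emph{finishing by listing}.

\paragraph{Step 1: the degrees agree.}
By Lemma~\ref{lem:uniform}, after splitting into $O(1)$ cases we may assume that all $R_e$ are $\sigma$-uniform. For $S\subseteq[k]$ put $V_S=\bigcup_{i\in S}V_i$. For $j\notin S$ and $e\in E_j$ let
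\[ d_e(j\mid S)=\log_m\deg_{R_e}\big((V_S\cap e)\cup V_j\mid V_S\cap e\big). \]
This number does not increase when $S$ grows.

Take any order of the classes, and let $S_j$ be the set of classes before $j$. Uniformity and telescoping give
\begin{equation}\label{eq:tele}
\sum_{j:\,e\in E_j}d_e(j\mid S_j)\le1+k\sigma\qquad\text{for all }e\in E^+.
\end{equation}
Let $d_j=\min_{e\in E_j}d_e(j\mid S_j)$. We can extend partial tuples class by class, always through a relation that attains the minimum. This generates at most $m^{\sum_jd_j}$ candidates. So we finish by listing unless $\sum_jd_j>\rho-\sigma$ for every order. In that case, \eqref{eq:tele} yields
\[ \sum_j\sum_{e\in E_j}\lambda_e\big(d_e(j\mid S_j)-d_j\big)\le\rho(1+k\sigma)-\sum_jd_j=O(\sigma). \]
All summands are nonnegative, and every pair $(j,S)$ with $j\notin S$ occurs in some order. Hence
\begin{equation}\label{eq:agree}
|d_e(j\mid S)-d_{e'}(j\mid S)|=O(\sigma)\qquad\text{for all }j\notin S\text{ and }e,e'\in E_j.
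\end{equation}

\paragraph{Step 2: the classes form a product.}
For each $j$ pick some $e_j\in E_j$, and put $X_j=R_{e_j}[V_j]$ and $a_j=\log_m|X_j|=d_{e_j}(j\mid\emptyset)$. All answers lie in $\prod_jX_j$.

No class $i<j$ lies in all edges of $E_j$, as this would imply $E_i\supsetneq E_j$. Start with $S=[j-1]$ and run through the edges $e\in E_j$. Deleting from $S$ the classes outside $e$ does not change $d_e(j\mid S)$. Moving to the next edge changes it by $O(\sigma)$, by~\eqref{eq:agree}. At the end $S$ is empty. Thus $d_e(j\mid[j-1])=a_j\pm O(\sigma)$ for every $e\in E_j$.

By~\eqref{eq:tele}, the sum $a(e)=\sum_{j:\,e\in E_j}a_j$ is at most $1+O(\sigma)$ for every $e\in E^+$. Since $a_j\ge d_j$, we obtain
\[ \rho-\sigma\le\sum_ja_j\le\sum_j\lambda(E_j)\,a_j=\sum_{e\in E^+}\lambda_e\,a(e)\le\rho+O(\sigma). \]
It follows that $a(e)\ge1-O(\sigma)$ for all $e\in E^+$, and that $(\lambda(E_j)-1)a_j=O(\sigma)$ for all $j$. If some $e\in E^+$ avoids $V_j$, then $a_j\le\sum_ia_i-a(e)$. Otherwise $\lambda(E_j)=\rho>1$, and so $a_j=O(\sigma)$. Altogether,
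\begin{equation}\label{eq:sizes}
\sum_ja_j\le\rho+O(\sigma)\qquad\text{and}\qquad a_j\le\rho-1+O(\sigma)\ \text{ for all }j.
\end{equation}

\paragraph{Step 3: every relation compresses.}
Split each $X_j$ into $\sigma$-uniform pieces, and treat the $O(1)$ combinations of pieces separately. From now on $X_j$ and $a_j$ refer to the chosen pieces, and~\eqref{eq:sizes} still holds. We finish by listing unless $\sum_ja_j>\rho-\sigma$.

For every $e\in E$, including those outside $E^+$, put $c_{e,j}=a_j-\log_m|X_j[e\cap V_j]|\ge0$. By uniformity, a tuple of $R_e$ has at most $m^{k\sigma+\sum_jc_{e,j}}$ extensions to $\prod_jX_j$. So we finish by listing unless
\begin{equation}\label{eq:compress}
\sum_jc_{e,j}\ge\rho-1-O(\sigma)\qquad\text{for all }e\in E.
\end{equation}
Let $j(e)$ maximize $c_{e,j}$, and let $c'_e=\max_{j\ne j(e)}c_{e,j}$. Combining~\eqref{eq:sizes} and~\eqref{eq:compress} gives
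\begin{equation}\label{eq:few}
|X_{j(e)}[e\cap V_{j(e)}]|\le m^{kc'_e+O(\sigma)}.
\end{equation}
In words, a relation that compresses only one part almost ignores that part.

\paragraph{Step 4: the instances.}
Let $\gamma_0=\min\{1,\rho-1\}/(2k)$. Choose constants $\gamma_0>\gamma_1>\dots>\gamma_{|E|+1}=\sigma$, each sufficiently small in terms of the previous one, $H$, and $\psi$. Some interval $[\gamma_{i+1},\gamma_i)$ contains none of the $|E|$ numbers $c'_e$. Put $\gamma=\gamma_i/(2\rho)$ and $N=\prod_j|X_j|$. Then $m\le N\le m^{\rho+O(\sigma)}\le m^{2\rho}$, so $N^\gamma\le m^{\gamma_i}$.

By~\eqref{eq:sizes}, the $a_j$ other than the largest one sum to at least $1-O(\sigma)$. Hence at least two parts are large. By~\eqref{eq:compress}, each $X_{j(e)}$ is large as well.

If $c'_e\ge\gamma_i$, then the indicator function of $R_e$ compresses two parts, with the projections as the maps $g$. We take it as a factor.

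If $c'_e<\gamma_{i+1}$, we branch on the value $y$ of an answer on $e\cap V_{j(e)}$. In branch $y$ we use two factors. The first checks that $x_{j(e)}$ projects to $y$. It depends on one part only, so it ignores a large part. The second checks membership in $R_e$ with $y$ substituted, so it ignores $X_{j(e)}$.

The branches partition the answers, and by~\eqref{eq:few} there are $m^{O(\gamma_{i+1})}$ of them. If $\gamma_{i+1}$ is small enough, then this number is at most $m^{\psi(\gamma)}$, and $N\le m^{\rho+\psi(\gamma)}$. This proves Lemma~\ref{lem:reduction}.\qed

\section{Algorithms for Product Instances}\label{sec:product}

We prove Lemma~\ref{lem:product}. We may assume $\xi\le\gamma/2$ and that $X_1$ is large. Pad each part to a power of two with dummy copies of one of its elements, and view the elements as bit strings. This changes $N$ by a constant factor. Put $n=\log N$ and $\nu=\lfloor\gamma n/8\rfloor$. A cell consists of all points that differ only in the last $\lfloor\xi n\rfloor$ bits of $x_1$.

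In each large part $X_i$ fix three disjoint sets of $\nu$ positions, called \emph{work}, \emph{tag}, and \emph{idle} positions, and let $S_i$ be their union. A \emph{fiber} of $X_i$ is a maximal set of strings that agree outside $S_i$.

\subsection{From Factors to Gates}

We use three kinds of operators on $\F^\Omega$.
\begin{itemize}
\item A \emph{fiber gate} on a large part $X_i$ maps $v$ to $x\mapsto d(x_i)\,v(\dots,\phi(x_i),\dots)$. Here $d$ is accessible, and $\phi$ is a permutation of $X_i$ that maps fibers onto fibers and is accessible together with its inverse. Weighted shifts of $X_i$ are fiber gates.
\item A \emph{swap gate} on a large part $X_i$ exchanges some work positions with equally many positions of $X_i$ outside $S_i$.
\item A \emph{factor gate} multiplies pointwise by an accessible function that ignores an entire large part, or ignores both $S_i$ and $S_{i'}$ for two different large parts.
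\end{itemize}

\begin{lemma}\label{lem:gates}
In time $N^{1-\Omega(1)}$, the problem reduces to computing the cell sums of $G_s\cdots G_1\mathbf 1$, where $\mathbf 1$ is the all-ones vector and $G_1,\dots,G_s$ are gates. The number $s$ is bounded in terms of $k,r,\gamma$.
\end{lemma}

\begin{proof}
Let $f$ be a factor that compresses two parts. For each of these parts $X_i$, sort it by the given map $g$ and cut it into blocks of size $2^{3\nu}$. The map $g$ is constant on all but $O(|X_i|N^{-\gamma})$ blocks. Call the elements of the other blocks \emph{exceptional}. Over all factors, only an $O(N^{-\gamma/2})$ fraction of each part is exceptional.

We sum directly over the points that have an exceptional coordinate and no dummy coordinate. For the rest, we add one factor per part that is $0$ on exceptional and dummy elements and $1$ elsewhere. These are factor gates, since two parts are large.

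We may now evaluate $f$ at the first elements of the two blocks that contain its arguments. This makes $f$ constant on blocks and does not change the product. Permute the two parts so that blocks become fibers. Multiplication by $f$ then equals these two permutations, followed by a factor gate, followed by their inverses.

It remains to express a permutation of $X_i$ by gates. Apply Lemma~\ref{lem:benes} with $S_i$ as one coordinate and the other positions split into groups of at most $\nu$. A permutation that changes only $S_i$ is a fiber gate. A permutation that changes only one other group is a fiber gate conjugated by a swap gate. All this takes time $\tO(\sum_i|X_i|)\le\tO(N^{1-\gamma})$.
\end{proof}

\subsection{Representations}

Let $c+1$ be the number of large parts, and let $\kappa,\eta$ be as in Lemma~\ref{lem:absorb}.

A \emph{frame} on a large part $X_j$ consists of an accessible identification $X_j\cong[Q]\times\bits^{I}$ and a matrix $U\in\F^{Q\times P}$. The idle positions belong to $I$, and the identification neither reads nor changes them. We require that $Q=N^{\Omega(1)}$, and that $P\le Q^{1-\delta}$ and $\kappa(c,\delta)\log Q\le\nu$ for some constant $\delta\in(0,1)$. The \emph{capacity} of the frame is $Q^{\eta(c,\delta)}$.

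\begin{definition}[Representation]
Let $X_z$ be a large part. A \emph{$z$-representation} of $v\in\F^\Omega$ is an expression
\[ v=\Phi\Big(\sum_{\ell\in[J]}(Uw_\ell)\prod_{i\ne z,\ X_i\text{ large}}F_{i,\ell}\Big) \]
with accessible ingredients, such that
\begin{itemize}
\item $U$ belongs to a frame on a large part other than $X_z$ and acts on its coordinate $[Q]$,
\item each function $F_{i,\ell}$ on $\Omega$ ignores $S_i$, and
\item $(\Phi u)(x)=d(x)\,u(\phi(x))$, where $d$ ignores $X_z$, and $\phi$ permutes each large part other than $X_z$ separately, mapping fibers onto fibers, and fixes the remaining coordinates.
\end{itemize}
The representation has \emph{slack} $\mu$ if $JN^\mu$ is at most the capacity of its frame. A \emph{state} of slack $\mu$ for $v$ consists of a $z$-representation of $v$ with slack $\mu$ for every large part $X_z$.
\end{definition}

The functions $w_\ell$ and $F_{i,\ell}$ may depend on $x_z$ arbitrarily, while $\Phi$ and $U$ commute with every operator that acts on $X_z$ alone.

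The vector $\mathbf 1$ has a state of positive constant slack. Take $J=1$, let $[Q]$ consist of $\lfloor\nu/\kappa(c,1/2)\rfloor$ tag bits of a large part other than $X_z$, and let $U$ be the all-ones column.

\begin{lemma}\label{lem:ops}
Suppose that we have a $z$-representation of $v$ with slack $\mu$.
\begin{enumerate}
\item[(a)] For any $O\subseteq X_z$ with $|O|\le N^\mu$ and any coefficients $\beta_y$, the vector $\sum_{y\in O}\beta_y\,v|_{x_z=y}$ can be tabulated in time $N^{1+o(1)}/|X_z|$.
\item[(b)] Let $M$ be a sum of $K$ accessible weighted permutations of $X_z$. Then $Mv$ has a $z$-representation with the same frame and $JK$ summands.
\item[(c)] For every fiber gate or factor gate $G$, the vector $Gv$ has a $z$-representation with slack $\mu$.
\end{enumerate}
In (b) and (c) no new tables are computed.
\end{lemma}

\begin{proof}
(a) Before $\Phi$ is applied, the required vector is a sum of $J|O|\le JN^\mu$ products of the form in Lemma~\ref{lem:absorb}. The sets $I_i$ are the idle positions of the $c$ large parts other than $X_z$. We tabulate this sum and then apply $\Phi$ entry by entry.

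(b) Move $M$ past $\Phi$. For each of the $K$ permutations, substitute it for $x_z$ in all $w_\ell$ and $F_{i,\ell}$, and multiply $w_\ell$ by its weight.

(c) A fiber gate on $X_z$ is covered by (b) with $K=1$. A fiber gate on another part is composed with $\Phi$. Now let $G$ multiply by $f$. If $f$ ignores $X_z$, multiply $d$ by $f$. Otherwise $f$ ignores $S_i$ for some $i\ne z$. Then so does $f\circ\phi^{-1}$, because $\phi$ acts on each part separately and maps fibers onto fibers. Since $f\cdot\Phi u=\Phi((f\circ\phi^{-1})\,u)$, it suffices to multiply every $F_{i,\ell}$ by $f\circ\phi^{-1}$.
\end{proof}

Part (c) is the reason why a factor has to compress two parts.

\subsection{Proof of Lemma~\ref{lem:product}}

By Lemma~\ref{lem:gates}, it suffices to prove the following statement.

\begin{lemma}
Fix $k,\gamma,\xi$. For every $s\ge0$ and $\mu>0$ there is an $\eps(s,\mu)>0$ such that, given a state of slack $\mu$ for $v$ and gates $G_1,\dots,G_s$, the cell sums of $G_s\cdots G_1v$ can be computed in time $O(N^{1-\eps(s,\mu)})$.
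\end{lemma}

\begin{proof}
We use induction on $s$. Only constantly many updates occur along a branch of the recursion, so all ingredients remain accessible.

For $s=0$, use the $1$-representation and Lemma~\ref{lem:ops}(a) to sum $v$ over the last $\lfloor\min\{\mu,\xi\}n\rfloor$ bits of $x_1$. Then add up the results within each cell. The time is $N^{1-\min\{\mu,\xi\}+o(1)}$.

Let $s\ge1$ and $\eps_1=\eps(s-1,\mu)$. If $G_1$ is a fiber gate or a factor gate, apply Lemma~\ref{lem:ops}(c) to all representations and recurse. So let $G_1$ be a swap gate on $X_z$ that exchanges the position sets $A$ and $B$. Put
\[ \theta=\min\Big\{\frac1{10},\frac{\eps_1}8\Big\},\qquad D=\Big\lfloor\min\Big\{\theta n,\ \frac{\mu n}2,\ \frac{\nu}{\kappa(c,\theta^2)}\Big\}\Big\rfloor. \]
Then $D\ge\omega n$ for a constant $\omega>0$ that depends only on $s,\mu,k,\gamma,\xi$. Let $C$ be a set of $D$ tag positions of $X_z$, and let $\tau$ be as in Lemma~\ref{lem:swap}. The gate $G_1$ is the same as flipping the bits in $C$ and then applying $\tau$. The flip is a fiber gate, so we apply it to the state and call the result $v$ again. It remains to handle
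\[ \tau v=\sum_{h=1}^L\Lambda_hv+Rv. \]
We recurse on each summand and add the resulting cell sums.

\emph{The shifts.} Each $\Lambda_h$ is a fiber gate, so $\Lambda_hv$ has a state of slack $\mu$. Since $L\le N^{4\theta}\le N^{\eps_1/2}$, these calls take total time $O(N^{1-\eps_1/2})$.

\emph{The low-rank term.} Write the matrix by which $R$ acts on an orbit as $U'W$, where $W$ has at most $2^{(1-\theta^2)D}$ rows. For every orbit in $X_z$ and every row of $W$, apply Lemma~\ref{lem:ops}(a) to the $z$-representation. This is allowed because $2^D\le N^{\mu}$. There are at most $|X_z|2^{-\theta^2D}$ such pairs. So we obtain the complete table of $w=Wv$ in time $N^{1-\theta^2\omega+o(1)}$.

The orbits and $U'$ form a frame on $X_z$ with $Q=2^D$ and $\delta=\theta^2$, since $A,B,C$ contain no idle position. For each large part $X_{z'}$ with $z'\ne z$, the identity $Rv=U'w$ is therefore a $z'$-representation with $J=1$. It has slack $\eta(c,\theta^2)\,\omega$, and it replaces the old $z'$-representation.

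For $z$ itself, observe that $R$ is a sum of $2^D$ weighted permutations of $X_z$, as it acts within orbits of that size. By Lemma~\ref{lem:ops}(b), the old $z$-representation yields one of $Rv$ with slack $\mu/2$.

Hence $Rv$ has a state of slack $\mu'=\min\{\mu/2,\ \eta(c,\theta^2)\,\omega\}$, and we recurse on it. Any positive $\eps(s,\mu)<\min\{\eps_1/2,\ \theta^2\omega,\ \eps(s-1,\mu')\}$ bounds the total time. This includes the $\tO(8^D)\le\tO(N^{0.3})$ time spent in Lemma~\ref{lem:swap}.
\end{proof}

The parameters are not chosen circularly. The shifts do not reduce the slack, so the saving $\eps_1$ that pays for them is fixed before $\theta$ and $D$. The low-rank term reduces the slack drastically, but it is a single term. Finally, no step branches on the value of a factor, as Lemma~\ref{lem:product} requires.

\section{Algorithms for Graph Patterns}\label{sec:graphs}

We prove Theorem~\ref{thm:graphs}. Give every host edge $e$ a variable $y_e$. Let $\mathcal Z_H$ be the sum, over all answers, of the product of the variables of their edges. We show that an arithmetic circuit for $\mathcal Z_H$ over $\F_p$ can be built in time $O(m^{2-\eps})$, for every prime $p=\Theta(\log^2m)$. Counting follows by setting all $y_e=1$ and Chinese remaindering.

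\subsection{Algorithm for $P$-graphs}

Let $H$ be a $P$-graph with $h$ nodes and $r$ paths. Choose constants $1/2=\gamma_0>\dots>\gamma_{h+1}>0$, each sufficiently small in terms of the previous one. Delete isolated host nodes, and split every color class by degree at the thresholds $m^{\gamma_i}$. We treat the $O(1)$ ways of choosing one piece per color separately.

For each choice, one of the $h+1$ degree ranges $(m^{\gamma_{i+1}},m^{\gamma_i}]$ is unused. Put $\gamma=\gamma_i$ and $\gamma'=\gamma_{i+1}$. Every color is now either \emph{light}, with degrees at most $m^{\gamma'}$, or \emph{heavy}, with at most $2m^{1-\gamma}$ nodes.

\emph{Case 1: a pole is heavy.} Deleting a pole leaves a forest. We try all nodes for this pole and use dynamic programming, in total time $O(m^{2-\gamma})$.

In the other cases both poles are light. For each path $j$ that has a heavy color, consider its first and its last heavy color, which may coincide. For host nodes $u,u'$ of these colors, let $T_j(u,u')$ be the total weight of the corresponding host paths from $u$ to $u'$. All values $T_j(u,u')$ are computed in time $O(m^{2-\gamma})$, with one linear-time pass for each $u'$.

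\emph{Case 2: some path has only light colors.} Then both poles lie in one connected component of light colors. Generate the $m^{1+O(\gamma')}$ copies of this component together with the adjacent heavy nodes. For each copy, multiply its weight by the appropriate entries of the tables $T_j$.

\emph{Case 3: every path has a heavy color.} Let $X_1,X_2$ be the color classes of the poles, padded to size $2m$. From a node of $X_1$, at most $m^{O(\gamma')}$ host paths lead to the first heavy color of path $j$. Number these prefixes, and number the suffixes at the nodes of $X_2$ in the same way. Branch on a prefix number and a suffix number for every $j$. This gives $m^{O(\gamma')}$ branches.

In one branch, let $g_j(x_1)$ and $g'_j(x_2)$ be the heavy ends of the selected prefix and suffix. Let $d_1(x_1)$ be the product of the weights of the selected prefixes, and define $d_2(x_2)$ likewise. A missing prefix or suffix has weight $0$ and an arbitrary end. The branch contributes
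\[ \sum_{x_1\in X_1}\sum_{x_2\in X_2}d_1(x_1)\,d_2(x_2)\prod_{j=1}^rT_j\big(g_j(x_1),g'_j(x_2)\big). \]
This is a product instance of volume $4m^2$ with parameter $\gamma/3$. The saving in Lemma~\ref{lem:product} does not depend on $\gamma'$. So for small $\gamma'$, all branches together take time $O(m^{2-\eps})$.

\emph{Enumeration.} In Case 1, run the linear-time preprocessing for forests once per node of the pole. In Cases 2 and 3, keep from the pass for $u'$ the edges that lead to $u'$. The paths counted by $T_j(u,u')$ can then be enumerated with constant delay. In Case 2 we store the extendable copies. In Case 3 we compute the cell counts at $y_e=1$ for cells of size $O(m^{\xi/2})$, and scan the nonempty cells for extendable pairs $(x_1,x_2)$.

\subsection{Proof of Theorem~\ref{thm:graphs}}

It remains to build the circuit for a general pattern $H$ without a $K_4$ or goggles induced minor. We use induction on the number of nodes. If $H$ has no clique separator, then it is a $P$-graph by~\cite[Lemma 2.6]{BG}, and we are done.

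Otherwise let $C$ be an inclusionwise minimal clique separator, and let $K$ be a component of $H-C$. Every node of $C$ has a neighbor in $K$. Hence $|C|\le2$, since $H$ has no $K_4$ minor. The patterns $H_1=H[K\cup C]$ and $H_2=H-K$ are smaller, so we have circuits for them.

By the Baur--Strassen theorem~\cite{BS}, a circuit can be extended in linear time to compute all first partial derivatives. The polynomial $y_e\,\partial\mathcal Z_{H_1}/\partial y_e$ is the total weight of the answers of $H_1$ that use $e$. If $C$ is an edge, substitute this polynomial for $y_e$ in $\mathcal Z_{H_2}$, for every host edge $e$ with colors $C$.

If $C=\{a\}$, fix an edge of $H_1$ at $a$ and an edge of $H_2$ at $a$. For each host node $u$ of color $a$, sum the above polynomials over the host edges of the first type at $u$. Then multiply the variables of the host edges of the second type at $u$ by this sum. In both cases $\mathcal Z_{H_2}$ turns into $\mathcal Z_H$.\qed

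\section{Algebraic Lemmas}\label{sec:algebra}

\subsection{Proof of Lemma~\ref{lem:swap}}

Split $A$ into $D$ pieces of size at most $\lceil n/D\rceil$, and split $B$ correspondingly. Let $\tau_i$ exchange the two $i$-th pieces and flip the $i$-th bit of $C$. The $\tau_i$ are commuting involutions with product $\tau$. Because of the bits in $C$, they generate a free action of $\mathbb Z_2^D$. Its orbits are the orbits in the statement.

Let $K=\sum_i(1-\tau_i)/2$. On an orbit, the characters of $\mathbb Z_2^D$ form a common eigenbasis. On a character of Hamming weight $j$, the operator $K$ has eigenvalue $j$ and $\tau$ has eigenvalue $(-1)^j$. Since $p>D$, there is a polynomial $q$ of degree at most $2\theta D$ with $q(j)=(-1)^j$ whenever $|j-D/2|\le\theta D$. Put $R=\tau-q(K)$. By Hoeffding's inequality and $\theta^2D\ge1$, its rank on an orbit is at most
\[ 2e^{-2\theta^2D}\,2^D\le2^{(1-\theta^2)D}. \]

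The operator $q(K)$ is a linear combination of the products $\tau_T=\prod_{i\in T}\tau_i$ with $|T|\le2\theta D$. Such a product exchanges at most $2\theta n+2\theta D$ pairs of bits. Once the XOR of each pair is fixed, $\tau_T$ is a translation. So $\tau_T$ is a sum of at most $2^{2\theta n+2\theta D}$ weighted shifts. In total, $L\le2^{D+2\theta n+2\theta D}\le2^{4\theta n}$. The coefficients and the factorization are found by linear algebra on $2^D\times2^D$ matrices.\qed

\subsection{Rectangular Products in Output Time}

Coppersmith~\cite{Cop} showed that very thin matrix products can be computed in almost the time needed to write the output. Lotti and Romani~\cite{LR} showed that the overhead in the exponent tends to zero as one dimension grows. We need zero overhead for an inner dimension $Q^{1-\delta}$ with arbitrarily small $\delta$. We prove this directly and make no claim that it is new. The degeneration with exponent $(g-a)^2$ below follows the separation technique in OpenAI's proof that the matrix multiplication exponent is at most $9/4$~\cite{OAI}.

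\begin{lemma}\label{lem:rect}
For every $\delta\in(0,1)$ there is an integer $\kappa\ge2$ such that, for $P\le Q^{1-\delta}$, a $Q\times P$ matrix and a $P\times Q^\kappa$ matrix can be multiplied with $Q^{1+\kappa+o(1)}$ operations. This holds over $\mathbb Q$ and over $\F_p$ for $p>\log Q$.
\end{lemma}

\begin{proof}
Fix an integer $q\ge4^{1/\delta}$ and put $\kappa=2(q+1)$. For a large constant $s$ let
\[ L=(q+1)s,\qquad Q_0=q^s,\qquad M=\Big\lceil4^{-s}\binom{qs}{s}\Big\rceil\ge(q/4)^s\ge Q_0^{1-\delta}. \]

\emph{An algebra.} Let $\mathcal A$ have basis $1,x_1,\dots,x_q$ with $x_ix_j=0$ for all $i,j$. Its multiplication has border rank at most $q+1$, because
\[ u_0v_j+u_jv_0=\lim_{\epsilon\to0}\epsilon^{-1}\big((u_0+\epsilon u_j)(v_0+\epsilon v_j)-u_0v_0\big). \]
The power $\mathcal A^{\otimes L}$ has a basis of monomials $x^{A,r}$ with $A\subseteq[L]$ and $r\in[q]^{|A|}$. The product of two monomials is zero if their sets intersect, and is the combined monomial otherwise.

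\emph{Labels.} Give each $s$-subset $A\subseteq[L]$ an independent uniform label $a(A)\in[4^{s+1}M]$. Call $A$ \emph{active} if $a(A)\le M$. An ordered pair $(A,B)$ of disjoint $s$-sets is \emph{good} if
\begin{enumerate}
\item[(i)] $A$ is the only active $s$-subset of $A\cup B$, and
\item[(ii)] no other $s$-set disjoint from $B$ has the label $a(A)$.
\end{enumerate}
The set $A$ is active with probability $4^{-s-1}$. Given this, each condition fails with probability at most $1/4$, by a union bound. There are $\binom Ls\binom{qs}s$ pairs, and $M\le2\cdot4^{-s}\binom{qs}{s}$. So some labeling has at least $\binom LsM/16$ good pairs. Fix it.

A \emph{column} is a triple $(A,B,b)$ with $(A,B)$ good and $b\in[q]^{L-2s}$. Let $T_0$ be the number of columns. Then $T_0\le(4q)^L\le Q_0^\kappa$. The term $\binom Lsq^{L-s}$ is the largest one in the binomial expansion of $(q+1)^L$, so
\[ Q_0T_0\ge\frac M{16}\binom Lsq^{L-s}\ge\frac{M(q+1)^L}{16(L+1)}. \]

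\emph{The embedding.} Let $\mathsf X$ be a $Q_0\times M$ matrix with rows indexed by $[q]^s$, and let $\mathsf Y$ be an $M\times T_0$ matrix. With indeterminates $y$ and $\epsilon$, form
\begin{align*}
\alpha&=\sum_{A\text{ active}}\ \sum_{r\in[q]^s}\ \sum_{u\in[M]}\mathsf X_{r,u}\;x^{A,r}\,y^{2a(A)+u}\,\epsilon^{-a(A)^2-a(A)u},\\
\beta&=\sum_{(A,B,b)}\ \sum_{v\in[M]}\mathsf Y_{v,(A,B,b)}\;x^{[L]\setminus(A\cup B),\,b}\,y^{-v}\,\epsilon^{a(A)v}.
\end{align*}
Fix a row $r$ and a column $(A,B,b)$, and put $g=a(A)$. Consider the coefficient of $x^{A,r}x^{[L]\setminus(A\cup B),b}\,y^{2g}$ in $\epsilon^{g^2}\alpha\beta$.

Suppose that a term of $\beta$ with column $(A',B',b')$ contributes to it. The matching term of $\alpha$ has an active set inside $A'\cup B'$, and by (i) this set is $A'$. The product is supported on $[L]\setminus B'$, so $B'=B$. With $a=a(A')$, the powers of $y$ force $u-v=2(g-a)$. The exponent of $\epsilon$ is therefore
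\[ g^2-a^2-a(u-v)=(g-a)^2. \]
It is nonnegative, and it vanishes only if $a=g$. In that case $u=v$, and $A'=A$ by (ii). Hence the coefficient equals $(\mathsf{XY})_{r,(A,B,b)}+O(\epsilon)$.

\emph{The cost.} The polynomial multiplication in $y$ has rank at most $4M$. So multiplying $Q_0\times M$ by $M\times T_0$ matrices has border rank at most $4M(q+1)^L\le64(L+1)Q_0T_0$. By Bini's theorem~\cite{Bini}, a border rank bound $R$ for this format gives algorithms with $R^{j(1+o(1))}$ operations for its $j$-th tensor power.

Take $j=\lceil\log_{Q_0}Q\rceil$. Then $Q_0^j\ge Q$, $M^j\ge P$, and $T_0^j=O(Q^\kappa)$. Processing the columns in batches of $T_0^j$ takes $(64(L+1))^jQ^{1+\kappa+o(1)}$ operations. The first factor is $O(Q^\zeta)$ with $\zeta=\log(64(L+1))/(s\log q)$, which tends to $0$ as $s$ grows. Note that $\kappa$ does not depend on $s$. Each fixed algorithm uses finitely many rational constants, so it also works modulo all large primes.
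\end{proof}

\subsection{Proof of Lemma~\ref{lem:absorb}}

We use induction on $c$, for all $\delta$ simultaneously.

For $c=1$, take $\eta=\delta/2$ and let $\kappa$ be the constant of Lemma~\ref{lem:rect} for $\delta/2$. Fix all bits of $y$ except for $\kappa\log Q$ positions in $I_1$. The required values are then the entries of the product of the matrices
\[ \big(F_{1,\ell}(o)\,U_{o,j}\big)_{o,\,(\ell,j)}\qquad\text{and}\qquad\big(w_\ell(j,y)\big)_{(\ell,j),\,y}. \]
The inner dimension is $JP\le Q^{1-\delta/2}$, so Lemma~\ref{lem:rect} applies.

Now let $c\ge2$. Let $(\kappa_0,\eta_0)$ and $(\kappa_1,\eta_1)$ be the constants for $(1,\delta)$ and $(c-1,\delta)$. Put
\[ \theta=\min\Big\{\frac1{10},\frac{\eta_0}{\kappa_1},\frac{\eta_1}{8\kappa_1}\Big\},\qquad n=\kappa_1\log Q,\qquad D=\lfloor\theta n\rfloor, \]
so that $2^D\le Q^{\eta_0}$. Let $(\kappa_2,\eta_2)$ be the constants for $(c-1,\theta^2)$, and set $\kappa=\kappa_1+1+\max\{\kappa_0,\kappa_2\}$. Choose $\eta\le\eta_1/2$ so small that $Q^\eta\le2^{\min\{\eta_2,\theta^2\}D}$.

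Pick disjoint sets $A,C\subseteq I_1$ and $B\subseteq I_2$ with $|A|=|B|=n$ and $|C|=D$. Since $\tau^2=1$, Lemma~\ref{lem:swap} gives
\[ 1=\sum_{h=1}^L\Lambda_h\tau+R\tau,\qquad L\le Q^{\eta_1/2}. \]
We apply this identity to each vector $v_\ell=(Uw_\ell)F_{1,\ell}$ and treat the two resulting sums separately.

\emph{The shifts.} We have $\Lambda_h\tau v_\ell=d_h\cdot(v_\ell\circ\pi_h)$, where $d_h$ depends only on $y$ and $\pi_h(y)=\tau(y\oplus e_h)$. Thus
\[ (\Lambda_h\tau v_\ell)\,F_{2,\ell}=U\big(d_h\cdot(w_\ell\circ\pi_h)\big)\cdot\big((F_{1,\ell}\circ\pi_h)\,F_{2,\ell}\big). \]
Since $F_{1,\ell}$ ignores $A$, the function $F_{1,\ell}\circ\pi_h$ ignores $B$. So does $F_{2,\ell}$, and hence their product counts as a single function. The sum over all $(\ell,h)$ has at most $Q^{\eta_1}$ summands, and the case $(c-1,\delta)$ computes it.

\emph{The low-rank term.} On each orbit write $R\tau=U'W$, where $W$ has at most $2^{(1-\theta^2)D}$ rows. We first tabulate all $w'_\ell=Wv_\ell$. For fixed $\ell$, a fixed orbit, and a fixed row of $W$, this is a sum of $2^D\le Q^{\eta_0}$ products. The case $(1,\delta)$ computes it, using the positions $I_1\setminus(A\cup C)$. The total time is
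\[ J\,2^{-\theta^2D}\,Q^{1+o(1)}|Y|\le Q^{1+o(1)}|Y|. \]
It remains to compute $\sum_\ell(U'w'_\ell)\prod_{i\ge2}F_{i,\ell}$. This is the case $(c-1,\theta^2)$, with the position inside an orbit in the role of $[Q]$ and with the sets $I_2\setminus B,I_3,\dots,I_c$. These sets have size at least $\kappa_2D$, and $J\le2^{\eta_2D}$. So the time is again $Q^{1+o(1)}|Y|$.\qed

\appendix
\section{Further Discussion and Related Work}

\paragraph{Mixed evaluation orders.}
The idea of writing a count as a signed sum and evaluating different terms in different orders comes from the refutations of the Exponential Time Hypothesis~\cite{Ant,OETH} and of the Hyperclique Hypothesis~\cite{Fis,ALPPW}. The induction in Lemma~\ref{lem:absorb}, where a swap either merges two factors or lowers a rank, is modeled on the hyperclique algorithms. Its statement is related to the rectangular $k$-wise products of~\cite{Rect}. Our contribution is the treatment of data-dependent coordinate changes in Section~\ref{sec:product}, together with the fact from Section~\ref{sec:reduction} that near-tightness of the AGM bound supplies the two compressed parts that this treatment needs.

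\paragraph{Orthogonal Vectors.}
Counting orthogonal pairs among $m$ vectors of dimension $c\log m$ is a special case of the query in Section~\ref{sec:example} with $r=\lceil2c\rceil$. The subquadratic algorithm of Chan and Williams~\cite{CW} exploits the structure of orthogonality, whereas Lemma~\ref{lem:product} allows arbitrary tables $T_i$. A saving in Theorem~\ref{thm:main} that is independent of $r$ for these queries would refute the low-dimensional Orthogonal Vectors conjecture. Our saving tends to zero with $r$.

\end{document}
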